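\documentclass[10pt,reqno]{amsart}
\usepackage[a4paper,centering]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\calM}{\mathcal M}
\newcommand{\calG}{\mathcal G}
\newcommand{\calW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fn}{\mathfrak n}
\newcommand{\bfe}{\mathbf e}
\newcommand{\pf}{\mathrm{pf}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ad}{\operatorname{Ad}}
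\newcommand{\gr}{\operatorname{gr}}
\newcommand{\spz}{\rightsquigarrow}

\begin{document}

\title{Chains of Newton strata and Griffiths transversality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the number of times that the Newton polygon of an $F$-isocrystal can jump along a chain of specializations. Our first result is that in rank $n$ there are at most $n^2/4$ jumps, whatever the slopes and the dimension of the base. Our second result concerns integral generic slopes: the number of jumps is then at most the largest dimension of a variation of Hodge structure of the same type. As an application we settle the Grothendieck--Koblitz problem on chains of Newton polygons for $F$-isocrystals with structure group a split reductive group $G$. Every chain in the Kottwitz set $B(G,\mu)$ is realized over a Noetherian $F$-finite base if and only if $\mu$ is minuscule. The proofs rest on an invariant which measures the inseparability needed to pull a lattice back through Frobenius, and which drops by one at each jump.
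\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p$. Throughout, $X$ is a Noetherian $\Fp$-scheme which is $F$-finite, meaning that its Frobenius is a finite map. The main examples are varieties and spectra of power series rings over a perfect field. Let $G$ be a connected reductive group over $\Q_p$. An $F$-isocrystal with $G$-structure on $X$, or \emph{$G$-isocrystal}, has a Newton point $\nu_x$ at every $x\in X$. A \emph{Newton chain of length $m$} is a sequence of specializations
\[
x_0\spz x_1\spz\dots\spz x_m\qquad\text{with}\qquad \nu_{x_0}\succ\nu_{x_1}\succ\dots\succ\nu_{x_m}.
\]
We say that it \emph{realizes} this sequence of Newton points.

\subsection{Motivation and context}
Grothendieck showed that Newton points can only decrease under specialization \cite{Gro74,Kat79,RR96}. For $p$-divisible groups he conjectured that there is no other constraint, and Koblitz \cite{Kob75} extended the conjecture from pairs of Newton polygons to chains. Oort proved both conjectures \cite{Oor00,Oor01}, and Hamacher \cite{Ham15} proved the version for Shimura varieties of PEL type.

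In these results the Newton strata are indexed by a Kottwitz set $B(G,\mu)$ with $\mu$ minuscule. Crystalline cohomology in higher degree leads to arbitrary $\mu$, and so to the following question, which we call the \emph{Grothendieck--Koblitz problem}.
\begin{quote}
For which $\mu$ is every chain in $B(G,\mu)$ realized by a $G$-isocrystal?
\end{quote}
In two neighbouring theories the answer is ``for all $\mu$''. For local shtukas in equal characteristic this follows from a theorem of Viehmann \cite{Vie13}. For isocrystals on perfect schemes it follows from a theorem of He \cite{He16}, see Proposition~\ref{perfect}.

Over a variety an $F$-isocrystal also carries a connection, and Drinfeld and Kedlaya discovered that this constrains the slopes. Consecutive generic slopes of an indecomposable $F$-isocrystal on a smooth variety differ by at most $1$ \cite[Theorem 1.1.5]{DK17}. They also prove a version for reductive groups, and Kramer-Miller \cite{KM19} has given another proof. They view their theorem as an analogue of a consequence of Griffiths transversality, namely that the Hodge numbers of an indecomposable variation of Hodge structure have no gaps.

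This gap condition does not decide the problem. Take $G=\mathrm{SO}_{2n}$ with $n\ge4$ and $\mu=(1,1,0,\dots,0)$, the Hodge type of a surface with $p_g=2$. Or take $G=E_8$ with $\mu$ the highest coroot. In both cases every Newton point in $B(G,\mu)$ pairs to at most $1$ with every simple root.

In Hodge theory, transversality has a second and subtler consequence. The tangent space of a variation is an \emph{abelian} subspace of the horizontal tangent space, which bounds the dimension of the variation \cite{CKT89,Rob14}. We show that Newton stratifications obey the same bound.

\subsection{Main results}
Our first theorem applies to all $F$-isocrystals.

\begin{theorem}[Theorem~\ref{boundA}]\label{introA}
Let $M$ be an $F$-isocrystal of rank $n$ on $X$, with slopes $\lambda_1\le\dots\le\lambda_n$ at a point $x_0$. The length $m$ of a Newton chain starting at $x_0$ satisfies
\[
m\ \le\sum_{0<\lambda_j-\lambda_i\le1}(\lambda_j-\lambda_i)\ \le\ \frac{n^2}{4}.
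\]
\end{theorem}

\begin{remark}
The first inequality is an equality on the Lubin--Tate deformation space of height $n$. By Oort's theorem, $p$-divisible groups of height $n$ give chains of length at least $\frac12\lfloor n^2/4\rfloor$. So the longest Newton chain in rank $n$ has length of order $n^2$. We do not determine the exact constant. The gap condition alone allows lengths of order $n^3$.
\end{remark}

Suppose that $\nu$ is a Newton point with $\langle\alpha,\nu\rangle\in\Z$ for all absolute roots $\alpha$ of $G$. Let $a(\nu)$ be the largest size of a set of roots $\alpha$ with $\langle\alpha,\nu\rangle=1$, no two of which add up to a root. This is the largest dimension of a horizontal submanifold of the complex flag variety attached to $\nu$, see \cite{Rob14}.

\begin{theorem}[Theorem~\ref{boundB}]\label{introB}
Let $\calM$ be a $G$-isocrystal on $X$. If $\nu_{x_0}$ pairs integrally with all roots, then a Newton chain starting at $x_0$ has length at most $a(\nu_{x_0})$.
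\end{theorem}

\begin{remark}
For generic slopes $0,1,\dots,n-1$ the theorem allows $\lfloor n/2\rfloor$ jumps. This is attained by a direct sum of Tate twists of the cohomology of independent elliptic curves, with a constant line added if $n$ is odd. By contrast, the poset of Newton polygons contains chains of length at least $(n^3-n)/12$ starting from this polygon.
\end{remark}

Combined with purity, the two theorems control the size of the strata.

\begin{corollary}[Corollary~\ref{codim}]
For a non-degenerate locally free $F$-crystal of rank $n$ on an irreducible variety over a perfect field, every irreducible component of every Newton stratum has codimension at most $n^2/4$.
\end{corollary}

In the two examples above, a maximal chain in $B(G,\mu)$ has length $2n-3$ and $29$ respectively, while $a(\mu)$ is at most $2n-4$ and $28$. So no maximal chain is realized. In general we obtain the following answer to the problem.

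\begin{theorem}[Theorem~\ref{GK}]\label{introC}
Let $G$ be split and let $\mu$ be a dominant cocharacter. Every chain in $B(G,\mu)$ is realized by a $G$-isocrystal on some Noetherian $F$-finite scheme if and only if $\mu$ is minuscule.
\end{theorem}

In particular, if $\mu$ is not minuscule, no $G$-isocrystal on a variety has non-empty strata $X_b$, for $b\in B(G,\mu)$, which satisfy the closure relations $\overline{X_b}=\bigcup_{b'\le b}X_{b'}$.

\begin{remark}
The hypothesis that $G$ is split cannot be dropped. For $G=\operatorname{Res}_{\Q_{p^2}/\Q_p}\GL_2$, the cocharacters $((2,0),(0,0))$ and $((1,0),(1,0))$ have the same Kottwitz set, and its chains are realized on a Hilbert modular surface.
\end{remark}

\subsection{The method}
Let $M$ be an $F$-isocrystal over a field $K$. Over the perfection of $K$ the Frobenius $F$ is bijective, so a lattice $N$ has preimages $F^{-\ell}N$. We say that $M$ has \emph{exponent at most $r$} if, for some $N$, these are defined over purely inseparable extensions of degree $O(p^{r\ell})$.

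A jump of the Newton polygon along a discrete valuation is detected by a Hasse invariant. Passing from $N$ to $F^{-\ell}N$ divides its order by $p^\ell$. A factor $p^\ell$ of the degree is therefore spent on ramification, and the exponent of the special fibre is smaller by one (\S\ref{sec:exponent}).

It remains to bound the exponent at the generic point (\S\ref{sec:frames}, \S\ref{sec:bounds}). It is familiar from $p$-divisible groups that Frobenius pullbacks split the slope filtration to higher and higher precision \cite{Zin01}. We count the $p$-th roots that this requires. Pairs of slopes at distance greater than $1$ require none, by an integral version of the Cartier operator argument of \cite[\S3]{DK17}. For integral slopes, the integrability of the connection imposes quadratic relations on the rest. We analyse these with Kostant's theorem, as Robles \cite{Rob14} does in Hodge theory.

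\section{Notation and generalities}

\subsection{Isocrystals and lattices}\label{sec:lattices}
A chain of specializations lies in every open neighbourhood of its last point, so we may take $X$ to be affine. We use a definition of $F$-isocrystal that needs no smoothness.

\begin{definition}
A \emph{test ring} is a $p$-adically complete, $p$-torsion free ring $B$ with a map $\Spec B/p\to X$. An \emph{isocrystal} $M$ assigns to each test ring a finite projective $B[\frac1p]$-module $M(B)$, compatibly with base change. An \emph{$F$-isocrystal} is an isocrystal with an isomorphism $\mathrm{Frob}_X^*M\cong M$. A \emph{$G$-isocrystal} is an exact $\Q_p$-linear tensor functor from $\operatorname{Rep}_{\Q_p}G$ to $F$-isocrystals.
\end{definition}

Convergent $F$-isocrystals \cite{Ogu84} and non-degenerate locally free $F$-crystals define $F$-isocrystals in this sense, with the same Newton polygons.

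Let $R$ be a ring over $X$ with a finite $p$-basis $z_1,\dots,z_q$, for instance an $F$-finite field or discrete valuation ring. We recall some standard facts, see \cite[\S1]{BM90}. There is a test ring $\tilde R$ with $\tilde R/p=R$. Its module $\Omega^1$ of continuous differentials is free on the $dz_i$, where we use the same letters for lifts. Every map $R\to B/p$ to the reduction of a test ring lifts to a map $\tilde R\to B$. In particular $\tilde R$ has a Frobenius lift $\sigma$, and there is a $\sigma$-equivariant lift $\tilde R\to W(R^\pf)$, where $R^\pf$ is the perfection.

The module $M(\tilde R)$ carries an integrable connection $\nabla$ and a $\sigma$-linear map $F$ commuting with $\nabla$. If $f,f'\colon\tilde R\to B$ agree modulo $p$, the identification $f'^*M(\tilde R)\cong M(B)\cong f^*M(\tilde R)$ is
\begin{equation}\label{taylor}
f'^*s\longmapsto\sum_I\frac{(f'(z)-f(z))^I}{I!}\,f^*(\nabla^Is).
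\end{equation}
The coefficients with $I\neq0$ are divisible by $p$, because $v_p(I!)<|I|$.

\begin{definition}
A \emph{lattice over $R$} is a finite free $\tilde R$-submodule $\Lambda\subset M(\tilde R)$ which spans $M(\tilde R)$ and satisfies $\nabla\Lambda\subset\Lambda\otimes\Omega^1$.
\end{definition}

By \eqref{taylor}, the pullback of a lattice along a map $R\to R'$ does not depend on the lift of this map. If $R$ is perfect, then $\tilde R=W(R)$, the condition on $\nabla$ is empty, and $F$ is bijective. We say that a lattice over $R^\pf$ is \emph{defined over $R$} if it is the pullback of a lattice over $R$.

\subsection{The Cartier operator}
Let $K$ be an $F$-finite field. Write $\Omega^\bullet$ for the continuous de Rham complex of $\tilde K$, and $\Omega_K^\bullet$ for its reduction modulo $p$. Put $\tau=p^{-i}\sigma$ on $\Omega^i$, so that $d\tau=p\tau d$. Cartier's theorem says that $\tau$ induces an isomorphism $\Omega^i_K\to H^i(\Omega_K^\bullet)$. The inverse defines the Cartier operator $C$ on closed forms, and $C$ is multiplicative.

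\begin{lemma}\label{jacobson}
Let $\calW\subset\Omega^1_K$ be a $K$-subspace spanned by closed forms $\eta$ with $C\eta\in\calW$. Then $\calW$ maps to zero in $\Omega^1_{K'}$ for a purely inseparable extension $K'/K$ of degree at most $p^{\dim\calW}$.
\end{lemma}
\begin{proof}
Consider the derivations of $K$ that annihilate $\calW$. They are stable under brackets, as the forms $\eta$ are closed. They are stable under $p$-th powers by Cartier's formula
\[
\eta(\partial^p)=\partial^{p-1}(\eta(\partial))+(C\eta)(\partial)^p.
\]
By Jacobson's correspondence they are the derivations of $K$ over some subfield containing $K^p$. Hence $\calW$ has a basis of exact forms $df_i$, and we adjoin the $p$-th roots of the $f_i$.
\end{proof}

\begin{lemma}\label{exact}
Let $\alpha\in\Omega^s$ be exact in $\Omega^\bullet[\frac1p]$. If its reduction $\bar\alpha$ is fixed by $C$, then $\bar\alpha=0$.
\end{lemma}
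\begin{proof}
Write $\alpha=d\beta$ with $p^k\beta$ integral. If $k=0$, then $\bar\alpha=C\bar\alpha=0$. Let $k\ge1$. We claim that for $j=k,k-1,\dots,0$ one can write
\[
\alpha=d\gamma+\tau d\beta'\qquad\text{with $p^j\gamma$, $p^jd\beta'$ and $p^{k-1}\beta'$ integral.}
\]
For $j=k$ take $\gamma=\beta$ and $\beta'=0$. Given such an expression with $j\ge1$, we have $d(p^j\gamma)+\tau(p^jd\beta')\equiv0$ modulo $p$. By Cartier's theorem $p^jd\beta'\equiv0$, so $p^j\gamma$ is closed modulo $p$. Thus $p^j\gamma=\tau\gamma_1+d\gamma_2+p\gamma_3$ with integral $\gamma_i$. Replacing $\gamma$ by $p^{1-j}\gamma_3$ and $\beta'$ by $\beta'+p^{1-j}\gamma_1$ gives the expression for $j-1$.

For $j=0$ we find that $\bar\alpha=C\bar\alpha$ is the reduction of $d\beta'$. We conclude by induction on $k$, applied to $d\beta'$.
\end{proof}

\section{The exponent of an $F$-isocrystal}\label{sec:exponent}

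\begin{definition}
Let $M$ be an $F$-isocrystal over an $F$-finite field $K$, and let $r\in\R$. We say that $M$ has \emph{exponent at most $r$} if there are a lattice $N$ over $K^\pf$ and fields $K\subset K_\ell\subset K^\pf$, for $\ell\ge0$, such that
\[
F^{-\ell}N\text{ is defined over }K_\ell\qquad\text{and}\qquad[K_\ell:K]=O(p^{r\ell}).
\]
\end{definition}

Since degrees are at least $1$, this forces $r\ge0$. The next statement is the heart of the paper.

\begin{proposition}\label{drop}
Let $A$ be an $F$-finite discrete valuation ring with fraction field $K$ and residue field $\kappa$. Let $M$ be an $F$-isocrystal on $A$ whose two fibres have different Newton polygons. If $M_K$ has exponent at most $r$, then $M_\kappa$ has exponent at most $r-1$.
\end{proposition}
\begin{proof}
Choose $N$ and $K_\ell$ as in the definition. The integral closure $A_\ell$ of $A$ in $K_\ell$ is an $F$-finite discrete valuation ring. Let $\kappa_\ell\subset\kappa^\pf$ be its residue field and $e_\ell$ its ramification index over $A$.

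\emph{Step 1: extending the lattices.} Let $\Lambda_\ell^\circ$ be a lattice over $K_\ell$ that pulls back to $F^{-\ell}N$. The ring $\tilde A_\ell$ is regular local of dimension $2$, and we may take $\tilde K_\ell$ to be the completion of its localization at $(p)$. Put $\Lambda_\ell=M(\tilde A_\ell)\cap\Lambda_\ell^\circ$. This module is finitely generated and stable under $\nabla$, and it generates $\Lambda_\ell^\circ$. It has depth $2$, because $\Lambda_\ell/p$ embeds in $\Lambda^\circ_\ell/p$. So it is free, and it is a lattice over $A_\ell$.

Let $L_\ell$ be its pullback to $A^\pf$. The lattices $L_\ell$ and $F^{-\ell}L_0$ agree over $K^\pf$. Since $W(A^\pf)[\frac1p]\cap W(K^\pf)=W(A^\pf)$, they are equal. Let $\bar L_0$ be the pullback of $L_0$ to $\kappa^\pf$. Pulling $\Lambda_\ell$ back to $\kappa_\ell$, we see that $F^{-\ell}\bar L_0$ is defined over $\kappa_\ell$.

\emph{Step 2: a Hasse invariant.} Choose $i$ such that the least slope of $\wedge^iM$ is not the same at the two points of $\Spec A$. Let $B_k$ be the matrix of $F^k$ in a basis of $\wedge^iL_0$. Let $a_k\le a_k'$ be the $p$-adic valuations of $B_k$ and of its image over $W(\kappa^\pf)[\frac1p]$. By the Dieudonn\'e--Manin classification, $a_k/k$ and $a'_k/k$ tend to the two least slopes. So we may fix $k$ with $a_k<a_k'$.

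The entries of $p^{-a_k}B_k$ modulo $p$ then generate a non-zero proper principal ideal of the valuation ring $A^\pf$. Let $h(L_0)>0$ be its valuation, normalized so that $K^\times$ has value group $\Z$. It does not depend on the basis. Define $h(L_\ell)$ in the same way, with the same $i$ and $k$.

\emph{Step 3: ramification.} Applying $F^{-\ell}$ to a basis replaces $B_k$ by $\sigma^{-\ell}(B_k)$. Hence $h(L_\ell)=p^{-\ell}h(L_0)$. We can also compute $h(L_\ell)$ in a basis of $\wedge^i\Lambda_\ell$, using a $\sigma$-equivariant lift $\tilde A_\ell\to W(A^\pf)$. In that basis the matrix of $F^k$ has entries in $\tilde A_\ell[\frac1p]$, so $h(L_\ell)\in e_\ell^{-1}\Z$. It follows that $e_\ell\ge p^\ell/h(L_0)$. Therefore
\[
[\kappa_\ell:\kappa]\le[K_\ell:K]/e_\ell=O(p^{(r-1)\ell}).\qedhere
\]
\end{proof}

\begin{corollary}\label{chain}
Let $M$ be an $F$-isocrystal on $X$ with a Newton chain $x_0\spz\dots\spz x_m$. If $M$ has exponent at most $r$ over some finitely generated extension $K$ of $k(x_0)$, then $m\le r$.
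\end{corollary}
\begin{proof}
The case $m=0$ is clear. Otherwise let $\mathcal O$ be the local ring of $\overline{\{x_0\}}$ at $x_1$. It is excellent, being Noetherian and $F$-finite. So it is dominated by a discrete valuation ring $A$ with fraction field $K$ which is essentially of finite type over $\mathcal O$. To construct $A$, adjoin a transcendence basis of $K$ and localize at the extension of the maximal ideal. Then blow up the closed point, normalize in $K$, and localize at a generic point of the exceptional divisor.

The ring $A$ is $F$-finite, and its residue field is finitely generated over $k(x_1)$. By Proposition~\ref{drop} and induction, $m-1\le r-1$.
\end{proof}

\section{Frames}\label{sec:frames}

In this section $M$ is an $F$-isocrystal over an $F$-finite field $K$, with slopes $\lambda_1\le\dots\le\lambda_n$.

\subsection{Valuations on matrices}
Let $b\in\GL_n(\Q_p)$ be the Dieudonn\'e--Manin normal form with these slopes. It sends the $i$-th standard vector to $p^{d_i}$ times the $w(i)$-th, for a permutation $w$. The average of the $d_i$ over a cycle of $w$ is the slope of that cycle. So we can choose $y_i\in\Q$ with
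\begin{equation}\label{weights}
y_{w(i)}+d_i=y_i+\lambda_i .
\end{equation}
If all slopes are integers, we take $w=1$ and $y_i=0$.

We consider $n\times n$ matrices $Z$ of functions or forms over $\tilde K[\frac1p]$. The position $(i,j)$ has \emph{degree} $\lambda_j-\lambda_i$, and $Z_\delta$ denotes the part of $Z$ of degree $\delta$. For $t\in\R$ put
\[
o_{ij}(t)=y_i-y_j-t(\lambda_j-\lambda_i),\qquad v_t(Z)=\min_{i,j}\bigl(v_p(Z_{ij})+o_{ij}(t)\bigr).
\]
These are the Moy--Prasad valuations along a line in the building of $\GL_n$. They satisfy $v_t(ZZ')\ge v_t(Z)+v_t(Z')$ and $v_t(dZ)\geq v_t(Z)$. In degree $0$ they do not depend on $t$. Put $\phi(Z)=b\sigma(Z)b^{-1}$. If $Z$ has degree $\delta$, then \eqref{weights} gives
\begin{equation}\label{phival}
v_t(\phi Z)=\begin{cases}v_t(Z)-\delta&\text{for a matrix of functions,}\\ v_t(Z)+1-\delta&\text{for a matrix of $1$-forms.}\end{cases}
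\end{equation}

\begin{lemma}\label{cartier}
Let $Z$ be a matrix of functions and $\eta$ a matrix of $1$-forms, both of degree $\delta$. Suppose that $v_t(Z)\ge s$, $v_t(\phi\eta)\ge s$ and $v_t(dZ-\phi\eta)>s$. Then $v_t(\phi\eta)>s$, and there is a matrix $g$ of degree $\delta$ with $v_t(g)\ge s+\delta$ and $v_t(Z+\phi g)>s$.
\end{lemma}
\begin{proof}
Only the positions with $k=s-o_{ij}(t)\in\Z$ matter. There $Z_{ij}=p^kf$ and $(\phi\eta)_{ij}=p^k\tau\eta'$, with $f$ and $\eta'$ integral and $df\equiv\tau\eta'$ modulo $p$. By Cartier's theorem $\eta'\equiv0$, and $f\equiv\sigma(f')$ for some $f'\in\tilde K$. Define $g$ by $(\phi g)_{ij}=-p^k\sigma(f')$ at these positions, and by $(\phi g)_{ij}=0$ elsewhere.
\end{proof}

\subsection{Frames and their transformation rules}
The module $M(\tilde K)$ has a unique increasing $F$-stable filtration whose graded pieces are isoclinic of increasing slopes \cite[Theorem 14.4.15]{Ked10}. This slope filtration is stable under $\nabla$. Indeed, the linear map $M_{\le\lambda}\to(M/M_{\le\lambda})\otimes\Omega^1$ induced by $\nabla$ commutes with Frobenius, so it vanishes for slope reasons.

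\begin{definition}
Let $\bfe=(e_1,\dots,e_n)$ be a basis of $M(\tilde K)$ adapted to the slope filtration. Write
\[
\nabla\bfe=\bfe\,\omega,\qquad F\bfe=\bfe\,(1+u)b .
\]
The matrices $\omega$ and $u$ have no components of negative degree. We call $\bfe$ a \emph{frame} if $v_t(\omega_0)>0$ and $v_t(u_0)>0$. A frame is \emph{$t$-bounded} if
\[
v_t(\omega_\delta)\ge0\quad\text{and}\quad v_t(u_\delta)\ge0\qquad\text{for }0<\delta\le1 .
\]
It is \emph{strictly $t$-bounded} if these inequalities are strict.
\end{definition}

The fact that $F$ commutes with $\nabla$ reads
\begin{equation}\label{horiz}
du+\omega(1+u)=(1+u)\,\phi\omega .
\end{equation}
The basis $\bfe(1+g)$ has the matrices
\begin{equation}\label{gauge}
\omega'=(1+g)^{-1}\bigl(dg+\omega(1+g)\bigr),\qquad 1+u'=(1+g)^{-1}(1+u)(1+\phi g).
\end{equation}
If $g$ has degree $\delta>0$, the components of degree less than $\delta$ do not change, and
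\begin{equation}\label{gauge2}
\omega'_\delta=\omega_\delta+dg+\omega_0g-g\omega_0,\qquad u'_\delta=u_\delta+(1+u_0)\phi g-g(1+u_0).
\end{equation}

\begin{lemma}\label{exist}
After a finite separable extension of $K$, there is a frame. It is $t$-bounded for $t\ll0$.
\end{lemma}
\begin{proof}
First work over the separable closure. On a graded piece of slope $d/h$, in lowest terms, the operator $p^{-d}F^h$ is unit-root. Its fixed vectors therefore form a $\Q_{p^h}$-structure. This structure is a module over the division algebra generated by $\Q_{p^h}$ and $F$, so it is a sum of Dieudonn\'e--Manin blocks. Hence there is an adapted basis with $u_0=0$. Now \eqref{horiz} gives $\omega_0=\phi\omega_0$, and so $\omega_0=0$ by \eqref{phival}.

Approximate this basis $p$-adically by an adapted basis over a finite separable extension of $K$. A close enough approximation is a frame. The last claim is clear from the formula for $v_t$.
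\end{proof}

\begin{lemma}\label{basechange}
Let $K'/K$ be a finite extension and let $f\colon\tilde K\to\tilde K'$ be a lift. Give $\tilde K'$ any Frobenius lift $\sigma'$. If $\bfe$ is a $t$-bounded frame, so is $f^*\bfe$. Its matrices satisfy $\omega'=f(\omega)$, and $v_t(u'_\delta-f(u_\delta))>0$ for $\delta<1$.
\end{lemma}
\begin{proof}
Write $\nabla^I\bfe=\bfe\,G_I$. In degrees at most $1$ we have $v_t(G_I)\ge0$, by induction on $|I|$. Put $\zeta=\sigma'f(z)-f\sigma(z)$. By \eqref{taylor},
\[
1+u'=f(1+u)\Bigl(1+\sum_{I\ne0}\frac{\zeta^I}{I!}f(\phi G_I)\Bigr).
\]
By \eqref{phival}, the part of degree $\delta\le1$ of the sum has valuation at least $1-\delta$.
\end{proof}

\subsection{From bounded frames to lattices}
Fix a frame $\bfe$ over $K$. From now on we only use frames obtained from $\bfe$ by purely inseparable base changes and by changes of basis $1+g$ with $g$ of positive degrees.

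For $t\in\Z$ and such a frame $\bfe'$, let $\Lambda_t(\bfe')$ be the span of the vectors $p^{\lceil-y_i-t\lambda_i\rceil}e'_i$. It is preserved by all matrices $Z$ with $v_t(Z)\ge0$. Its associated graded is therefore stable under $\nabla$, and it pulls back to a lattice $T_t$ in $\gr M$ over $K^\pf$ that does not depend on $\bfe'$. By \eqref{weights} and $v_t(u_0)>0$, we have $F(T_{t+1})=T_t$.

Over $K^\pf$ the slope filtration has a unique $F$-equivariant splitting. It turns $T_t$ into a lattice $N_t$ in $M$ over $K^\pf$, and
\begin{equation}\label{shift}
N_{t+\ell}=F^{-\ell}N_t .
\end{equation}

\begin{proposition}\label{defined}
Let $t\in\Z$. If there is a $t$-bounded frame over a finite purely inseparable extension $K'$ of $K$, then $N_t$ is defined over $K'$.
\end{proposition}
\begin{proof}
Write $v=v_t$. We first change the frame so that $v(\omega)\ge0$ and $v(u)\ge0$ in all degrees.

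Let $\delta>1$, and suppose that this holds in degrees less than $\delta$. By \eqref{horiz}, also $v(\phi\omega)\ge0$ in these degrees. Put
\[
s=\min\bigl(v(u_\delta),v(\phi\omega_\delta)\bigr).
\]
Since $\delta>1$, formula \eqref{phival} gives $v(\omega_\delta)>s$. So it suffices to achieve $s\ge0$.

Suppose that $s<0$. In the degree $\delta$ part of \eqref{horiz}, every term other than $du_\delta$ and $\phi\omega_\delta$ has valuation greater than $s$. Hence $v(du_\delta-\phi\omega_\delta)>s$. Lemma~\ref{cartier} shows that $v(\phi\omega_\delta)>s$, and it provides a matrix $g$. Pass to the frame given by $1+g$. By \eqref{gauge2} we have $v(u'_\delta)>s$. Moreover $v(\omega'_\delta-\omega_\delta)\ge s+\delta$, so $v(\phi\omega'_\delta)>s$. Thus $s$ has increased. As $s$ lies in a discrete set, we reach $s\ge0$ after finitely many steps. Induction over the finitely many degrees gives the desired frame $\bfe'$.

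Since $v(\omega)\ge0$, the module $\Lambda_t(\bfe')$ is a lattice over $K'$. Pull it back to $K^\pf$ along the $\sigma$-equivariant lift. The splitting of the slope filtration is given by a basis $\bfe'(1+g)$, where $g$ has positive degrees and $(1+u)(1+\phi g)=(1+g)(1+u_0)$. In degree $\delta>0$ this says
\[
(1+u_0)\phi g_\delta-g_\delta(1+u_0)=-u_\delta-\sum_{0<\epsilon<\delta}u_{\delta-\epsilon}\,\phi g_\epsilon .
\]
By \eqref{phival} the left side has valuation $v(\phi g_\delta)$. By induction $v(\phi g_\delta)\ge0$ for all $\delta$, and so $v(g)>0$. Hence $\Lambda_t(\bfe')$ pulls back to $N_t$.
\end{proof}

\subsection{Crossing a wall}
Let $S(t)$ be the set of positions $(i,j)$ with $0<\lambda_j-\lambda_i\le1$ and $o_{ij}(t)\in\Z$. We call $t$ a \emph{wall} if $S(t)$ is non-empty. The walls form a discrete set.

Let $Z$ be a matrix of degree $\delta\in(0,1]$ with $v_t(Z)\ge0$. Its \emph{leading entries} are the reductions modulo $p$ of $p^{o_{ij}(t)}Z_{ij}$, for the positions $(i,j)\in S(t)$ of degree $\delta$. They all vanish if and only if $v_t(Z)>0$.

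\begin{proposition}\label{wall}
Suppose given a $t$-bounded frame over $K'$.
\begin{enumerate}
\item There is a strictly $t$-bounded frame over a purely inseparable extension $K''/K'$ of degree at most $p^{\#S(t)}$.
\item If the slopes are integers, the leading entries of $\omega_1$ are closed and fixed by $C$. If $\calW\subset\Omega^1_{K'}$ is their span, one can take $[K'':K']\le p^{\dim\calW}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $v=v_t$. First adjoin the $p$-th roots of the leading entries of $u_\delta$ for all $0<\delta<1$. If the slopes are integers, there are none. By Lemma~\ref{basechange} we now have $v(du_\delta)>0$ for $\delta<1$. In these degrees also $v(\phi\omega_\delta)>0$, by \eqref{phival}. So \eqref{horiz} gives $v(\omega_\delta)>0$ for $\delta<1$, and in degree $1$ it gives
\[
v(du_1+\omega_1-\phi\omega_1)>0 .
\]
The leading entry of $\phi\omega_1$ at $(w(i),w(j))$ is the image under $\tau$ of the leading entry of $\omega_1$ at $(i,j)$. Hence the leading entries of $\omega_1$ are closed, and $C$ permutes them. It fixes them if $w=1$.

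Next pass to the extension given by Lemma~\ref{jacobson} for their span. The total degree is then as claimed in (1) and (2). By Lemma~\ref{basechange} and \eqref{phival}, we now have
\begin{equation}\label{positive}
v(\omega_\delta)>0,\qquad v(\phi\omega_\delta)>0,\qquad v(u_\delta)\ge0\qquad\text{for all }\delta\le1 .
\end{equation}

Finally, treat the degrees $0<\delta\le1$ in increasing order. By \eqref{horiz} and \eqref{positive} we have $v(du_\delta)>0$. Lemma~\ref{cartier}, with $\eta=0$ and $s=0$, gives $g$ of degree $\delta$ with $v(g)\ge\delta$ and $v(u_\delta+\phi g)>0$. By \eqref{gauge}, the change of frame $1+g$ preserves \eqref{positive}. By \eqref{gauge2} it achieves $v(u_\delta)>0$, and it does not affect lower degrees.
\end{proof}

\section{Two bounds for Newton chains}\label{sec:bounds}

\subsection{Arbitrary slopes}

\begin{theorem}\label{boundA}
Let $M$ be an $F$-isocrystal on $X$ with slopes $\lambda_1\le\dots\le\lambda_n$ at $x_0$. Put
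\[
c=\sum_{0<\lambda_j-\lambda_i\le1}(\lambda_j-\lambda_i).
\]
Then $c\le n^2/4$, and every Newton chain starting at $x_0$ has length at most $c$.
\end{theorem}
\begin{proof}
By Lemma~\ref{exist} there are a finite extension $K$ of $k(x_0)$, an integer $t_0$, and a $t_0$-bounded frame over $K$. We now let $t$ increase from $t_0$.

The function $t\mapsto v_p(Z_{ij})+o_{ij}(t)$ is continuous, and it can vanish only when $o_{ij}(t)\in\Z$. So a $t$-bounded frame is strictly $t$-bounded if $t$ is not a wall. Likewise, a strictly $t$-bounded frame stays bounded up to and including the next wall. At each wall we apply Proposition~\ref{wall}. This produces a $(t_0+\ell)$-bounded frame over a purely inseparable extension $K_\ell$ with
\[
\log_p[K_\ell:K]\le\sum_{t_0\le t<t_0+\ell}\#S(t)=c\ell+O(1).
\]
The last equality holds because a position of degree $\delta$ is counted $\delta\ell+O(1)$ times. By Proposition~\ref{defined} and \eqref{shift}, the lattice $F^{-\ell}N_{t_0}$ is defined over $K_\ell$. So $M_K$ has exponent at most $c$, and Corollary~\ref{chain} applies.

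To bound $c$, choose $s\in[0,1)$ uniformly at random. If $0<\lambda_j-\lambda_i\le1$, the integers $\lfloor\lambda_i+s\rfloor$ and $\lfloor\lambda_j+s\rfloor$ have opposite parity with probability $\lambda_j-\lambda_i$. Among $n$ integers there are at most $n^2/4$ pairs of opposite parity.
\end{proof}

\begin{corollary}\label{codim}
Let $M$ be a non-degenerate locally free $F$-crystal on an irreducible variety $X$ over a perfect field. Define $c$ using the generic slopes. Then every irreducible component of every Newton stratum has codimension at most $c$.
\end{corollary}
\begin{proof}
Let $x$ be the generic point of such a component. No other point of $\Spec\mathcal O_{X,x}$ has the same Newton polygon as $x$. By the purity theorem \cite[Theorem 4.1]{dJO00}, on any integral closed subscheme of this local scheme, the locus where the polygon is not the generic one is empty or of pure codimension one. Starting at the generic point and applying this repeatedly, we reach $x$ by a Newton chain of length $\dim\mathcal O_{X,x}$.
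\end{proof}

\subsection{Integral slopes}
We need one statement from Lie theory, for which compare \cite{Rob14}.

\begin{lemma}\label{kostant}
Let $\fv=\bigoplus_{i\in\Z}\fv_i$ be a graded semisimple Lie algebra over a field of characteristic $0$. Let $\nu$ be the coweight that defines the grading over an algebraic closure. Let $Q^\bullet$ be the quotient of $\wedge^\bullet\fv_{-1}^*$ by the ideal generated by the image of the dual bracket $\fv_{-2}^*\to\wedge^2\fv_{-1}^*$. Then $Q^s=0$ for $s>a(\nu)$.
\end{lemma}
\begin{proof}
We may assume that the field is algebraically closed. Put $\fn=\bigoplus_{i<0}\fv_i$, and grade the complex $\wedge^\bullet\fn^*$ by giving $\fv_{-i}^*$ weight $i$. In weight $s$ this complex ends with
\[
\wedge^{s-2}\fv_{-1}^*\otimes\fv_{-2}^*\longrightarrow\wedge^s\fv_{-1}^*\longrightarrow0 .
\]
So $Q^s$ is the part of weight $s$ of $H^s(\fn)$.

Choose a positive system containing the roots of $\fn$. By Kostant's theorem \cite[Theorem 5.14]{Kos61}, every irreducible $\fv_0$-submodule of $H^s(\fn)$ contains a vector of weight $-\sum_{\alpha\in\Sigma}\alpha$ for the Cartan subalgebra. Here $\Sigma$ consists of $s$ roots of $\fn$ and is the inversion set of an element of the Weyl group.

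If the submodule lies in $Q^s$, then all roots in $\Sigma$ have degree $-1$. An inversion set contains every root that is a sum of two of its elements. So no two elements of $\Sigma$ add up to a root, and the set $-\Sigma$ shows that $s\le a(\nu)$.
\end{proof}

\begin{theorem}\label{boundB}
Let $\calM$ be a $G$-isocrystal on $X$. Suppose that $\nu=\nu_{x_0}$ pairs integrally with all roots. Then every Newton chain starting at $x_0$ has length at most $a(\nu)$.
\end{theorem}
\begin{proof}
Let $\fg$ be the Lie algebra of the derived group, and put $M=\calM(\fg)$. The sum of the positive slopes of $M$ at $x$ is $\langle2\rho,\nu_x\rangle$, where $2\rho$ is the sum of the positive roots. So a Newton chain for $\calM$ is also one for $M$.

The slopes of $M$ at $x_0$ are integers, and hence so are the walls. We run the proof of Theorem~\ref{boundA} using part (2) of Proposition~\ref{wall}. It then suffices to prove the following. For $t\in\Z$ and any $t$-bounded frame over a finite extension $K$ of $k(x_0)$, the span $\calW$ of the leading entries of $\omega_1$ has dimension at most $a(\nu)$.

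\emph{Step 1: the graded Lie algebra.} We may replace $K$ by its separable closure, which does not change $\dim\calW$. Solving successive Artin--Schreier equations, we find $g$ of degree $0$ with $v_t(g)>0$ and $(1+u_0)(1+\sigma g)=1+g$. The change of frame $1+g$ preserves the leading entries of $\omega_1$. It achieves $u_0=0$, and therefore $\omega_0=0$.

The frame now gives a $\Q_p$-basis of
\[
\fv=\bigoplus_{i\in\Z}(\gr_iM(\tilde K))^{F=p^i}.
\]
The bracket of $\fg$ induces a morphism $\beta\colon M\otimes M\to M$. It respects the slope filtrations, and it makes $\fv$ a graded Lie algebra over $\Q_p$. The slope filtration splits over $K^\pf$. So, after extension of scalars, $\fv$ is isomorphic to $\fg$ with the grading given by $\nu$. In particular $\fv$ is semisimple.

\emph{Step 2: the quadratic relations.} Let $H^\bullet$ be the cohomology algebra of $\Omega^\bullet[\frac1p]$. The integrability of $\nabla$ gives
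\[
d\omega_1=0,\qquad d\omega_2+\omega_1\wedge\omega_1=0 .
\]
So $\omega_1$ has a class $\chi\in\operatorname{End}(\fv)\otimes_{\Q_p}H^1$. It lowers the grading by one and satisfies $\chi\wedge\chi=0$.

Write the matrix of $\beta$ in our frame as $\beta_0+\beta_1+\cdots$, where $\beta_j$ lowers the grading by $j$. Then $\beta_0$ is the bracket of $\fv$. Since $\beta$ is horizontal,
\[
d\beta_1+\omega_1\beta_0=\beta_0(\omega_1\otimes1+1\otimes\omega_1).
\]
Thus $\chi$ takes values in the derivations of $\fv$. These are inner, so $\chi\in\fv_{-1}\otimes H^1$, and the relation $\chi\wedge\chi=0$ says that $[\chi,\chi]=0$. In other words, the algebra map $\wedge^\bullet\fv_{-1}^*\to H^\bullet$ defined by $\chi$ factors through $Q^\bullet$. By Lemma~\ref{kostant}, a wedge product of more than $a(\nu)$ entries of $\omega_1$ is exact in $\Omega^\bullet[\frac1p]$.

\emph{Step 3: reduction modulo $p$.} The entries of $p^{-t}\omega_1$ are integral, and their reductions are the leading entries. Choose $s=\dim\calW$ of them with linearly independent reductions, and let $\alpha\in\Omega^s$ be their wedge product. Its reduction is non-zero, and it is fixed by $C$ by Proposition~\ref{wall}(2). By Lemma~\ref{exact}, the form $\alpha$ is not exact in $\Omega^\bullet[\frac1p]$. Hence $s\le a(\nu)$.
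\end{proof}

\section{The Grothendieck--Koblitz problem}

In this section $G$ is split, with split reductive model $\calG$ over $\Z_p$, and $\mu$ is a dominant cocharacter. We call $\mu$ \emph{minuscule} if $|\langle\alpha,\mu\rangle|\le1$ for all roots $\alpha$. The Newton map is injective on $B(G,\mu)$, and we identify this poset with its image.

\begin{theorem}\label{GK}
The following are equivalent.
\begin{enumerate}
\item The cocharacter $\mu$ is minuscule.
\item Every chain in $B(G,\mu)$ is realized by a $G$-isocrystal on $\Spec k[[z_1,\dots,z_q]]$, for some $q$ and some algebraically closed field $k$.
\item Every chain in $B(G,\mu)$ is realized by a $G$-isocrystal on some Noetherian $F$-finite scheme.
\end{enumerate}
\end{theorem}

It is clear that (2) implies (3). We prove the other two implications in turn.

\subsection{The obstruction}

\begin{proof}[Proof that (3) implies (1)]
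The poset $B(G,\mu)$ is the product of the corresponding posets for the simple factors of the adjoint group \cite[\S6.5]{Kot97}. So we may assume that $G$ is simple and adjoint. We number simple roots and fundamental coweights $\varpi_i$ as in Bourbaki, and we fix a Weyl-invariant inner product. Our two bounds give two constraints.

\smallskip
(A) \emph{For every $i$, the number $\gamma_i=(\mu,\varpi_i)/(\varpi_i,\varpi_i)$ is at most $1$.}

Let $L$ be the centralizer of $\varpi_i$. The basic element of $B(L,\mu)$ has Newton point $\gamma_i\varpi_i$, so this point lies in $B(G,\mu)$. Its slopes on the adjoint representation lie in $\gamma_i\Z$. If $\gamma_i>1$, then Theorem~\ref{boundA} applies to this representation with $c=0$. So the chain $\gamma_i\varpi_i\succ0$ is not realized.

\smallskip
(B) \emph{If $\mu'$ is dominant and $\mu-\mu'$ is a sum of positive coroots, then $\langle\rho,\mu'\rangle\le a(\mu')$.}

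The point $\mu'$ lies in $B(G,\mu)$. By a theorem of Chai and Kottwitz, a maximal chain from $\mu'$ to the basic element has length $\langle\rho,\mu'\rangle$ plus half the defect of the basic element; see \cite[Theorem 7.4]{Cha00} and \cite[Theorem 3.4]{Vie20}. The defect is non-negative, so (B) follows from Theorem~\ref{boundB}.

\smallskip
Suppose first that $\mu\ne0$ lies in the coroot lattice. Let $\theta$ be the highest root. Then $\mu-\theta^\vee$ is a sum of positive coroots \cite[\S2]{Ste98}. The only root that pairs to at least $2$ with $\theta^\vee$ is $\theta$. The roots that pair to $1$ fall into pairs $\{\alpha,\theta-\alpha\}$, say $k$ of them. Hence
\[
a(\theta^\vee)\le k<k+1=\langle\rho,\theta^\vee\rangle ,
\]
which contradicts (B). This settles the types $E_8$, $F_4$ and $G_2$. In the remaining types we may assume that $\mu$ is not in the coroot lattice.

\emph{Type $A_{n-1}$.} Write $\mu=(\mu_1,\dots,\mu_n)$ with sum zero. Then $\gamma_1=\frac n{n-1}\mu_1$ and $\gamma_{n-1}=-\frac n{n-1}\mu_n$. By (A) we get $\mu_1-\mu_n<2$, so $\mu$ is minuscule.

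\emph{Types $B_n$, $C_n$ and $D_n$.} In the standard coordinates $\gamma_1=\mu_1$, so $\mu_1\le1$. If the coordinates are not integers, they are all $\pm\frac12$, and $\mu$ is minuscule. Otherwise $\mu=(1^k,0^{n-k})$, up to the sign of the last coordinate in type $D_n$. As $\mu$ is not in the coroot lattice, the type is $B_n$ or $D_n$ and $k$ is odd. If $k=1$, then $\mu$ is minuscule.

If $k\ge3$, we apply (B) to $\mu'=(1,1,1,0,\dots,0)$. The roots that pair to $1$ with $\mu'$ are the $\varepsilon_i\pm\varepsilon_j$ with $i\le3<j$, together with $\varepsilon_1,\varepsilon_2,\varepsilon_3$ in type $B_n$. For fixed $j$, the six roots form three pairs $\{\varepsilon_i+\varepsilon_j,\ \varepsilon_{i+1}-\varepsilon_j\}$, with $i$ taken modulo $3$. Each pair adds up to a root. In type $B_n$, so do any two of $\varepsilon_1,\varepsilon_2,\varepsilon_3$. Three roots pair to $2$ with $\mu'$. Therefore
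\[
a(\mu')\le3(n-3)+1<3(n-3)+3\le\langle\rho,\mu'\rangle ,
\]
which contradicts (B).

\emph{Type $E_6$.} Write $\mu=\sum n_i\varpi_i$. The inequality $\gamma_1+\gamma_6\le2$ reads
\[
6n_1+6n_2+9n_3+12n_4+9n_5+6n_6\le8 .
\]
Since $\varpi_2=\theta^\vee$, only the minuscule coweights $\varpi_1$ and $\varpi_6$ remain.

\emph{Type $E_7$.} The inequality $\gamma_7\le1$ reads
\[
2n_1+3n_2+4n_3+6n_4+5n_5+4n_6+3n_7\le3 .
\]
Since $\varpi_1=\theta^\vee$ and $\varpi_7$ is minuscule, it remains to exclude $\varpi_2$. Its centralizer has type $A_6$. There are $35$ roots that pair to $1$ with $\varpi_2$ and $7$ that pair to $2$, so $\langle\rho,\varpi_2\rangle=49/2$. The $35$ roots correspond to the three-element subsets of a set with seven elements. Two of them add up to a root exactly when the subsets are disjoint. This relation defines a $4$-regular graph, in which an independent set contains at most half of the vertices. So $a(\varpi_2)\le17$, which contradicts (B).
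\end{proof}

\subsection{The construction}
We first realize chains over perfect rings, where $\mu$ plays no role. In this subsection a valuation ring is an $\Fp$-algebra and has algebraically closed fraction field.

\begin{proposition}\label{perfect}
Let $[b_0]>\dots>[b_m]$ be a chain in $B(G)$. There are a valuation ring $V$, primes $0=\mathfrak p_0\subset\dots\subset\mathfrak p_m$, and an element $b\in G(W(V)[\frac1p])$ whose class at $\mathfrak p_i$ is $[b_i]$.
\end{proposition}
\begin{proof}
We may refine the chain so that each element covers the next. For $m=1$ the statement is He's theorem \cite[Theorem 2.12]{He16} that the order on $B(G)$ is the closure order of $\sigma$-conjugacy classes. For the passage from a closure relation to a valuation ring see \cite[\S7.3]{GIZ}. For the triviality of $G$-torsors over $W(V)[\frac1p]$ see \cite[Lemma 6.4]{GIZ}.

For $m>1$, let $(V',b')$ have class $[b_0]$ at the generic point and $[b_1]$ at the closed point. Let $(V'',b'')$ realize $[b_1]>\dots>[b_m]$. After extending both valuation rings, we may assume that the residue field $\kappa$ of $V'$ is the fraction field of $V''$. Over $\kappa$ the elements $b'$ and $b''$ are $\sigma$-conjugate. The map $V'\to\kappa$ has a section, so after $\sigma$-conjugating $b'$ we may assume that they are equal. They then glue over the valuation ring $V=V'\times_\kappa V''$.
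\end{proof}

\begin{proof}[Proof that (1) implies (2)]
We may assume that the chain starts at $[\mu(p)]$. Let $(V,b)$ be as in Proposition~\ref{perfect}, and let $E$ be the fraction field of $V$.

\emph{Step 1: a lattice of type $\mu$.} Choose $h\in G(W(E)[\frac1p])$ with $h^{-1}b\sigma(h)=\mu(p)$. The Witt vector affine Grassmannian is ind-proper \cite{Zhu17,BS17}, and $V$ is strictly henselian. So $h=h_1h_2$ with $h_1\in G(W(V)[\frac1p])$ and $h_2\in\calG(W(E))$. Replace $b$ by $h_1^{-1}b\sigma(h_1)$.

The $V$-point of the Grassmannian defined by $b$ now lies generically in the Schubert cell of $\mu$. This cell is closed, since $\mu$ is minuscule. Hence $b\in\calG(W(V))\mu(p)\calG(W(V))$. After one more $\sigma$-conjugation, $b=g_V\mu(p)$ with $g_V\in\calG(W(V))$.

\emph{Step 2: truncation.} There is an integer $N$ such that, over any algebraically closed field $\kappa$, the Newton point of $g\mu(p)$ depends only on $g\in\calG(W(\kappa))$ modulo $p^N$.

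Indeed, the Newton point is determined by the least slopes in finitely many representations. After a twist, each of these is the least slope $\lambda$ of an $F$-crystal of a fixed rank $n$ with bounded Hodge slopes. So $\lambda$ lies in a fixed finite set. Katz's slope estimate \cite[1.4.3]{Kat79} gives $(j-n+1)\lambda\le v_p(F^j)\le j\lambda$ for $j\ge n$. Thus $\lambda$ is determined by $v_p(F^j)$ for one large $j$, and hence by $F$ modulo a fixed power of $p$.

Let $Y$ be the smooth affine $\Fp$-scheme that represents $R\mapsto\calG(W_N(R))$. Its points now have well-defined Newton points. The map $\Spec V\to Y$ given by $g_V$ yields specializations $\xi_0\spz\dots\spz\xi_m$ in $Y$ with the prescribed Newton points. Choose a flat local map
\[
\mathcal O_{Y,\xi_m}\to R=k[[z_1,\dots,z_q]]
\]
with $k$ algebraically closed. By going down, the chain lifts to $\Spec R$. Let $g_R\in\calG(W_N(R))$ be the tautological element.

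\emph{Step 3: the connection.} Put $\tilde R=W(k)[[z_1,\dots,z_q]]$, with $\sigma(z_i)=z_i^p$. The ghost map
\[
W_N(R)\to\tilde R/p^N,\qquad(a_0,\dots,a_{N-1})\mapsto\sum_ip^i\tilde a_i^{\,p^{N-1-i}},
\]
is a ring homomorphism, independent of the lifts $\tilde a_i$. Lift the image of $g_R$ to $g\in\calG(\tilde R)$. At every geometric point of $\Spec R$ we have $g\equiv\sigma^{N-1}(g_R)$ modulo $p^N$. So $g\mu(p)$ has the prescribed Newton points along our chain.

We equip it with a connection by the method of Faltings \cite[\S7]{Fal99}. We need $\omega\in\operatorname{Lie}\calG\otimes\Omega^1$ with
\[
\omega=-dg\,g^{-1}+\Ad(g\mu(p))\,\sigma(\omega).
\]
The form $\sigma(\omega)$ is divisible by $p$, and $p\Ad(\mu(p))$ is integral because $\mu$ is minuscule. So the right side is integral, and it is a contraction in $\omega$ for the $(z_1,\dots,z_q)$-adic topology. Hence there is a unique solution. Its curvature is fixed by $\Ad(g\mu(p))\sigma$, which raises the order of vanishing at the origin, so the curvature is zero.

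By Dwork's trick, the Frobenius structure makes the Taylor series \eqref{taylor} converge. The pair $(d+\omega,\ g\mu(p)\sigma)$ therefore defines a $G$-isocrystal on $\Spec R$, and it realizes the chain.
\end{proof}

\end{document}
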